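# Weights of projective representations of finite groups of Lie type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf G$ be a connected reductive group with connected centre over $\mathbb F_q$, and let $\ell\nmid q$ be a prime. We show that $\mathbb Z_\ell^\times$ acts on the unipotent $\ell$-blocks of $\mathbf G(\mathbb F_q)$ by self-equivalences. Through this action, Frobenius weights survive reduction modulo $\ell$ even when $q$ has small order. For large $\ell$, each unipotent decomposition number becomes the value at $1$ of a Laurent polynomial with nonnegative coefficients. We deduce a graded form of the Dudas–Malle conjecture, a parity law for decomposition numbers, and a vanishing theorem in terms of Lusztig's $a$-function. These results hold in every rank and for every order of $q$ modulo $\ell$.

## 1. Introduction

Let $\mathbf G$ be a connected reductive group over $\overline{\mathbb F}_q$ with connected centre, and let $\mathrm F$ be the Frobenius of an $\mathbb F_q$-structure. Choose an $\mathrm F$-stable maximal torus $\mathbf T$ in an $\mathrm F$-stable Borel subgroup. Write $\mathbf W$ for the Weyl group and $N$ for the number of positive roots. Let $\mathrm F^\delta$ be the first split power of $\mathrm F$, and put $\mathbf q=q^\delta$. Fix a prime $\ell\nmid q$.

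Eigenvalues of Frobenius on the cohomology of the Deligne–Lusztig varieties $X(w)$ are a principal tool for bounding decomposition numbers of $\mathbf G^{\mathrm F}$; see [Du], [DM], [E2]. After reduction, an eigenvalue only records a weight modulo twice the order of $\mathbf q$ in $\mathbb F_\ell^\times$. For the primes dividing $|\mathbf G^{\mathrm F}|$ this order is small, so most of the information is lost. We do two things:

1. we construct symmetries of the unipotent blocks which recover the weights;
2. we use the weights to prove general constraints on the decomposition matrix.

### 1.1. Adams operations

Let $\mathrm{Rep}^{\mathrm{unip}}\mathbf G^{\mathrm F}$ be the category of modules over the sum of the unipotent blocks of $\mathbb Z_\ell\mathbf G^{\mathrm F}$. We extend scalars as in Section 1.5 when discussing characters and indecomposable projectives.

**Theorem 1.1.** *There are self-equivalences $\Psi_u$ of $\mathrm{Rep}^{\mathrm{unip}}\mathbf G^{\mathrm F}$, for $u\in\mathbb Z_\ell^\times$, with $\Psi_u\Psi_{u'}\cong\Psi_{uu'}$. They fix every unipotent character, and $\Psi_u$ takes the Lusztig series of an $\ell$-element $s$ to that of $s^u$.*

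The functor $\Psi_u$ plays the role of a Frobenius for a field with "$u$ elements". We are free to take $u$ of order $\ell-1$, whatever $q$ is.

### 1.2. Graded decomposition numbers

Fix a square root of $\mathbf q$. By Lusztig [L1], [L2], each unipotent character $\chi$ determines a root of unity $\zeta_\chi$ and a class $\epsilon_\chi\in\mathbb Z/2$. Every eigenvalue of $\mathrm F^\delta$ on the $\chi$-part of any $H^*_c(X(w))$ has the form
$$\zeta_\chi\,\mathbf q^{i/2},\qquad i\equiv\epsilon_\chi\pmod 2 .$$
Let $R_w$ be the virtual character of $H^*_c(X(w))$, and set
$$\mathbb A=\begin{cases}\mathbb Z[v,v^{-1}]&\text{if }\ell>2N+1,\\ \mathbb Z[v]/(v^{2\ell-2}-1)&\text{otherwise.}\end{cases}$$

**Theorem 1.2.** *Suppose $\ell$ is good. Each indecomposable projective $P$ in a unipotent block has a graded unipotent character*
$$P(v)=\sum_\chi d_{\chi,P}(v)\,\chi,\qquad d_{\chi,P}(v)\in\mathbb A .$$
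*It has nonnegative coefficients, is well defined up to a power of $v^2$, and satisfies the following.*

1. *$d_{\chi,P}(1)$ is the decomposition number $\langle\chi,P\rangle$.*
2. *There is $c_P\in\overline{\mathbb F}_\ell^\times$ such that, whenever $v^i$ occurs in $d_{\chi,P}(v)$, we have $i\equiv\epsilon_\chi\pmod2$ and $\zeta_\chi\mathbf q^{i/2}$ reduces to $c_P$.*
3. *There are permutations $\chi\mapsto\chi^\dagger$ and $P\mapsto P^\dagger$, with $\zeta_{\chi^\dagger}=\zeta_\chi^{-1}$ and $\langle\chi^\dagger,R_w\rangle=\langle\chi,R_w\rangle$ for all $w$, such that*
$$d_{\chi^\dagger,P^\dagger}(v)=v^{2k}\,d_{\chi,P}(v^{-1})$$
*for an integer $k$ independent of $\chi$. If $\mathbf G$ is of classical type, both permutations are trivial.*

Write $\chi^*$ for the irreducible character which is, up to sign, the Alvis–Curtis dual of $\chi$. Put
$$Q_w(v)=\sum_{\chi,\,i}\big\langle\chi^*,\mathrm{IH}^{l(w)+i}(\overline{X(w)})\big\rangle\,v^i\,\chi .$$
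Let (KL) be the hypothesis that the $\ell$-canonical basis is the Kazhdan–Lusztig basis. We use it as in [E2]: indecomposable free-monodromic unipotent tilting sheaves remain indecomposable in characteristic zero. For a given root datum, it excludes finitely many primes.

**Theorem 1.3.** *Suppose $\ell$ is good and (KL) holds. Then for every $w\in\mathbf W$,*
$$Q_w(v)=\sum_P m_{w,P}(v)\,P(v),$$
*where the $m_{w,P}(v)\in\mathbb A$ have nonnegative coefficients.*

Collect the terms for which $\zeta_\chi\mathbf q^{i/2}$ has a given reduction, and set $v=1$. By Theorem 1.2(2) we recover the Dudas–Malle conjecture [DM, Conjecture 1.2] in the form proved by Eteve [E2]. That statement bounds a decomposition number by a sum over a congruence class of cohomological degrees. For $\ell>2N+1$, Theorem 1.3 bounds each of its graded pieces by a single degree.

### 1.3. Applications to decomposition numbers

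The first application does not need (KL), and it allows non-abelian defect groups.

**Theorem 1.4.** *Let $\ell$ be odd and good. Suppose that $\ell>2N+1$, or that $\mathbf q$ is a square modulo $\ell$. Let $P$, $\chi$ and $\psi$ be fixed by $\dagger$. If $\langle\chi,P\rangle$ and $\langle\psi,P\rangle$ are both odd, then $\zeta_\chi=\zeta_\psi$ and $\epsilon_\chi=\epsilon_\psi$.*

For classical groups, the unipotent decomposition matrix is therefore block diagonal modulo $2$, with blocks indexed by eigenvalues of Frobenius. Consider $\mathrm{SO}_{2n+1}(q)$ or $\mathrm{CSp}_{2n}(q)$, where a symbol of defect $2t+1$ has $\zeta_\chi=(-1)^{t(t+1)/2}$. In each column, the odd entries lie either all in rows of defect $\pm1$ modulo $8$, or all in rows of defect $\pm3$ modulo $8$.

Let $a_\chi$ be the order of vanishing at $0$ of the degree polynomial of $\chi$. Let (U) be the hypothesis that the indecomposable projectives can be labelled $P_\psi$ so that the unipotent part of $P_\psi$ is $\psi$ plus characters $\chi$ with $a_\chi>a_\psi$. By Brunat–Dudas–Taylor [BDT], it holds if the defining characteristic is good and $\ell$ is very good. Under (U), we multiply $P_\psi(v)$ by a power of $v$ so that $\psi$ has coefficient $1$, and we write $d_{\chi\psi}(v)$ for the coefficient of $\chi$.

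**Theorem 1.5.** *Suppose that $\ell>2N+1$ and that (KL) and (U) hold. If $\chi\ne\psi$ and $v^i$ occurs in $d_{\chi\psi}(v)$, then*
$$|i|<a_\chi-a_\psi,\qquad i\equiv\epsilon_\chi-\epsilon_\psi\pmod 2,\qquad \zeta_\chi\mathbf q^{i/2}\equiv\zeta_\psi .$$
*In particular, $\langle\chi,P_\psi\rangle=0$ if no integer $i$ satisfies these conditions.*

**Corollary 1.6.** *Keep these hypotheses, with $\mathbf G$ split of type $B$, $C$ or $D$, and let $d$ be the order of $q$ modulo $\ell$. If $\zeta_\chi\neq\zeta_\psi$, then $\langle\chi,P_\psi\rangle$ is even, and it vanishes when $a_\chi-a_\psi\le d$.*

### 1.4. Earlier work and limits of the method

We rely on the projectivity of tilting representations, due to Eteve [E2] and Zhu [Zh]. We also rely on the description of the unipotent blocks as a categorical trace [E1], [Zh], [GRV].

The closest work is [E3]. There Eteve uses the action of $\mathbb Z_\ell^\times$ on Soergel bimodules to vary the automorphism whose trace is taken, and proves genericity in $q$. Here $q$ stays fixed, and we study the action induced on the trace itself.

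The topological counterpart of Theorem 1.1 is the action of unstable Adams operations on fusion systems [BMO]; see also Rouquier's discussion in [Ro]. The idea of obtaining a grading from a Frobenius of large order modulo $\ell$ comes from [RSW], where one can choose $q$. Entries equal to $2$ between different Harish-Chandra series were computed in [OW], [Du] and [DN]. Theorem 1.4 places them in a general pattern.

We do not determine the decomposition matrix. In particular, we give no formula of Kazhdan–Lusztig type for the polynomials $d_{\chi,P}(v)$.

### 1.5. Notation and conventions

Let $\Lambda$ be a discrete valuation ring, finite over the Witt vectors of $\overline{\mathbb F}_\ell$. We assume that its fraction field $K$ splits $\mathbf G^{\mathrm F}$ and contains $\mathbf q^{1/2}$ and the $\zeta_\chi$. Congruences in $\Lambda$ are modulo its maximal ideal. Indecomposable projectives are taken over $\Lambda$.

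For good $\ell$, the unipotent characters form a basic set of the unipotent blocks [GH]. A projective module in these blocks is then determined by the unipotent part of its character.

We put $\Gamma=\mathbb Z_\ell^\times$ and $m=2(\ell-1)$, and we let $\mu\subset\Gamma$ be the cyclic subgroup of order $\ell-1$. The Kazhdan–Lusztig basis is $(\underline H_w)$, with $\underline H_s=H_s+v$. We write $Q$ for the $\mathbb Z[v^{\pm1}]$-linear map with $Q(\underline H_w)=Q_w(v)$.

## 2. Adams operations

### 2.1. Projective representations as a trace

Let $R$ be the completion of $\mathbb Z_\ell[X_*(\mathbf T)]$ at its augmentation ideal $I$, and let $J=I\cap R^{\mathbf W}$. For $u\in\Gamma$, let $\psi_u$ be the automorphism $e^\lambda\mapsto e^{u\lambda}$ of $R$. Frobenius acts on $R$ as $\psi_q\sigma$, where $\sigma^\delta=1$. The $\psi_u$ commute with $\mathbf W$ and $\sigma$.

For a simple reflection $s$, put $B_s=R\otimes_{R^s}R$. We write tensor products over $R$ as juxtaposition. Let $\mathcal S$ be the category of direct summands of finite sums of Bott–Samelson bimodules $B_{s_1}\cdots B_{s_r}$.

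Since the centre of $\mathbf G$ is connected, $R$ is free of rank two over $R^s$ and is generated by one element as an $R^s$-algebra. It is thus a Frobenius extension, and $\mathcal S$ is rigid. Restriction of scalars along $\psi_q\sigma$ is a monoidal automorphism $\Phi$ of $\mathcal S$.

The *twisted horizontal trace* $\mathcal T$ has an object $[B]$ for each $B\in\mathcal S$. Morphisms $[B]\to[B']$ are spanned by symbols $\langle C,f\rangle$, linear in $f$, where
$$C\in\mathcal S,\qquad f:CB\to B'\,\Phi C .$$
For $h:C\to C'$ and $g:C'B\to B'\,\Phi C$, we impose the relation
$$\langle C,\,g\circ(h\otimes1)\rangle=\langle C',\,(1\otimes\Phi h)\circ g\rangle .$$
Composition is given by
$$\langle C',f'\rangle\langle C,f\rangle=\langle C'C,\,(f'\otimes1)(1\otimes f)\rangle .$$
A map $f:B\to B'$ gives a morphism $[f]=\langle R,f\rangle$. In this way $R^{\mathbf W}$ acts centrally on $\mathcal T$.

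A *twisted trace* on $\mathcal S$ is a linear functor $t$ together with isomorphisms $t(CB)\cong t(B\,\Phi C)$, natural in both variables and multiplicative in $C$. Because $\mathcal S$ is rigid, $B\mapsto[B]$ is the universal twisted trace [BPW, Section 3]. In particular, there are rotation isomorphisms
$$\rho_B:[B]\to[\Phi B],\qquad \rho_B^{-1}=\langle B,\mathrm{id}_{B\,\Phi B}\rangle .$$
Apply the defining relation with $h=f$ and $g=\mathrm{id}$. This gives, for every $x:[B]\to[B']$,
$$\rho_{B'}\,x=\Phi(x)\,\rho_B. \tag{2.1}$$

We use the following results.

**Theorem 2.1** ([BR], [E1], [E2], [Zh]; see [E3, Section 1.1])**.**

1. *The category $\mathcal S$ is monoidally equivalent to the category of free-monodromic unipotent tilting sheaves. The functor $\Phi$ corresponds to $\mathrm F^*$, and $R$ acts by monodromy.*
2. *The functor sending $B$ to its tilting representation is a twisted trace, whose rotation is pullback along $\mathrm F$. It identifies the idempotent completion of $\mathcal T$ with the finitely generated projectives in $\mathrm{Rep}^{\mathrm{unip}}\mathbf G^{\mathrm F}$.*
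3. *The ring $R^{\mathbf W}$ acts on the Lusztig series of an $\ell$-element $s$ by evaluation at $s$.*

Part (2) is usually stated for the $\infty$-categorical trace of $\Phi$ on complexes over $\mathcal S$. There the mapping complex from $[B]$ to $[B']$ is the homotopy coend of the modules $\mathrm{Hom}(CB,B'\,\Phi C)$; compare [GHW]. Its $H^0$ is the module presented above. The tilting representations are projective generators placed in degree zero [E2], which gives our formulation.

We now regard $[B]$ as a projective representation. For a unipotent character $\chi$, put
$$V_\chi(B)=\mathrm{Hom}_{\mathbf G^{\mathrm F}}(\chi,K\otimes[B]).$$
By part (3) and semisimplicity over $K$,
$$K\otimes\big(\mathrm{Hom}([B],[B'])/J\big)=\bigoplus_\chi\mathrm{Hom}_K\big(V_\chi(B),V_\chi(B')\big). \tag{2.2}$$

### 2.2. The action of $\mathbb Z_\ell^\times$

Let $B^u$ denote the restriction of scalars of $B$ along $\psi_u$. This operation is monoidal and commutes with $\Phi$. We therefore get automorphisms of $\mathcal T$:
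$$\Psi_u[B]=[B^u],\qquad\Psi_u\langle C,f\rangle=\langle C^u,f\rangle .$$
They satisfy $\Psi_u\Psi_{u'}\cong\Psi_{uu'}$ and $\Psi_{\mathbf q}=\Phi^\delta$. By Theorem 2.1 they extend to self-equivalences of $\mathrm{Rep}^{\mathrm{unip}}\mathbf G^{\mathrm F}$.

**Definition 2.2.** An *equivariant bimodule* is an object $B\in\mathcal S$ with a $\mathbb Z_\ell$-linear action $u\mapsto u_B$ of $\Gamma$ such that
$$u_B(rbr')=\psi_u(r)\,u_B(b)\,\psi_u(r').$$

Thus $u_B$ is an isomorphism $B\to B^u$. Bott–Samelson bimodules are equivariant, with $u$ acting by $\psi_u$ in every tensor factor.

For equivariant $B$ and $B'$, we let $\Gamma$ act on $\mathrm{Hom}([B],[B'])$ by
$$u\cdot x=[u_{B'}]^{-1}\,\Psi_u(x)\,[u_B].$$
This action respects composition. If $C$ is also equivariant, the defining relation for $h=u_C$ gives
$$u\cdot\langle C,f\rangle=\langle C,u^{-1}fu\rangle. \tag{2.3}$$

Define an automorphism of $[B]$ by
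$$\theta_B=[\mathbf q_B]^{-1}\,\rho_{\Phi^{\delta-1}B}\cdots\rho_B .$$
By Theorem 2.1(2), this is the action of $\mathrm F^\delta$ attached to the Weil structure $\mathbf q_B^{-1}:\Phi^\delta B\to B$. From (2.1) we obtain
$$\mathbf q\cdot x=\theta_{B'}\,x\,\theta_B^{-1}. \tag{2.4}$$
So conjugation by Frobenius extends to an integral action of all of $\Gamma$.

### 2.3. Duality

Let $\mathbb DB$ be the module of left $R$-linear maps $B\to R$, with $(rfr')(b)=f(rbr')$. Objects of $\mathcal S$ are free as left modules, so there are isomorphisms
$$\mathbb DB\,\mathbb DC\xrightarrow{\ \sim\ }\mathbb D(BC),\qquad f\otimes g\longmapsto\big(b\otimes c\mapsto f(b\,g(c))\big).$$
Also $\mathbb DB_s\cong B_s$, since $R^s\subset R$ is Frobenius. Hence $\mathbb D$ is a contravariant monoidal involution of $\mathcal S$, and it fixes each Bott–Samelson bimodule up to isomorphism.

Transport of structure makes $\mathbb D$ commute, compatibly, with $\Phi$ and with the functors $B\mapsto B^u$. If $B$ is equivariant, so is $\mathbb DB$, with $u$ acting by $f\mapsto\psi_u\circ f\circ u_B^{-1}$.

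**Lemma 2.3.** *The functor $\mathbb D$ induces an $R^{\mathbf W}$-linear anti-equivalence of $\mathcal T$. For equivariant objects,*
$$\mathbb D(u\cdot x)=u\cdot\mathbb Dx,\qquad\mathbb D(\theta_B)=\theta_{\mathbb DB}^{-1}.$$

*Proof.* The functor $B\mapsto[\mathbb DB]$ is a twisted trace with values in $\mathcal T^{\mathrm{op}}$. Its structure maps are the inverses of the isomorphisms $[\mathbb DC\,\mathbb DB]\cong[\mathbb DB\,\Phi\mathbb DC]$. Universality gives a functor $\mathcal T\to\mathcal T^{\mathrm{op}}$ with $\mathbb D(\rho_B)=\rho_{\mathbb DB}^{-1}$.

The uniqueness in the universal property shows that its square is the identity and that it commutes with $\Psi_u$, through the corresponding isomorphisms on $\mathcal S$. Finally, $\mathbb D(u_B)=u_{\mathbb DB}^{-1}$. Substituting in the definitions of $u\cdot x$ and $\theta_B$ gives both formulas. ∎

## 3. Weights

### 3.1. Homogeneous bimodules

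Call a finite-dimensional representation of $\Gamma$ *algebraic* if it is a direct sum of characters $u\mapsto u^n$ with $n\in\mathbb Z$. Call an equivariant bimodule $B$ *homogeneous* if $\mathbb Q_\ell\otimes B/J^rB$ is algebraic for every $r$.

**Lemma 3.1.**

1. *Bott–Samelson bimodules are homogeneous. Homogeneity is preserved by tensor products, by $\Phi$ and by $\mathbb D$.*
2. *If $B$ and $B'$ are homogeneous, then the action of $\Gamma$ on (2.2) is algebraic.*

*Proof.* The identity of the dual torus is alone in its $\mathbf W$-orbit. Hence $I$ is nilpotent in $\mathbb Q_\ell\otimes R/J^rR$. This algebra is then generated by the elements $\log e^\lambda$, on which $\psi_u$ acts by $u$. So $R$ is homogeneous.

Modulo $J^r$, the bimodule $B_s$ is a quotient of $R/J^rR\otimes_{\mathbb Z_\ell}R/J^rR$. The same argument handles tensor products. The assertion for $\Phi$ holds because $\psi_q\sigma$ preserves $J$. Since $B$ is free as a left module, $\mathbb DB/J^r\mathbb DB$ embeds equivariantly in $\mathrm{Hom}_{\mathbb Z_\ell}(B/J^rB,R/J^rR)$. This proves (1).

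Next let $M$ and $M'$ be homogeneous, and put $H=\mathrm{Hom}_{\mathcal S}(M,M')$. Evaluation on generators of $M$ embeds $H$ in a finite sum of copies of $M'$. By the Artin–Rees lemma over $R^{\mathbf W}$, the kernel of
$$H\to\mathrm{Hom}_{\mathbb Z_\ell}(M/J^rM,\,M'/J^rM')$$
lies in $JH$ for large $r$. Thus $\mathbb Q_\ell\otimes H/JH$ is a subquotient of an algebraic representation, and is algebraic.

Finally, $\mathrm{Hom}([B],[B'])$ is spanned by the $\langle C,f\rangle$ with $C$ a Bott–Samelson bimodule. Take $M=CB$ and $M'=B'\,\Phi C$. By (2.3), the space (2.2) is a sum of equivariant images of algebraic representations. This proves (2). ∎

*Proof of Theorem 1.1.* It remains to find the effect of $\Psi_u$ on characters. The functor $\Psi_u$ sends the central element $z\in R^{\mathbf W}$ to $\psi_u^{-1}(z)$. By Theorem 2.1(3), it therefore takes the series of $s$ to the series of $s^u$.

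Since $\mathbf q$ has infinite order, a vector fixed by $\mathbf q$ in an algebraic representation is fixed by $\Gamma$. For a Bott–Samelson bimodule $B$, the central idempotents of $\bigoplus_\chi\mathrm{End}\,V_\chi(B)$ are fixed by $\mathbf q$, by (2.4). They are thus fixed by $\Gamma$. Every unipotent character occurs in some such $[B]$, so every unipotent character is fixed. ∎

### 3.2. Graded characters

For homogeneous $B$, let $V^i_\chi(B)$ be the eigenspace of $\theta_B$ on $V_\chi(B)$ for the eigenvalue $\zeta_\chi\mathbf q^{i/2}$. We call $i$ its *weight*.

**Proposition 3.2.** *For homogeneous $B$,*
$$V_\chi(B)=\bigoplus_{i\equiv\epsilon_\chi\ (2)}V_\chi^i(B).$$
*If $B=B_{s_1}\cdots B_{s_r}$, then*
$$\sum_{\chi,i}\dim V^i_\chi(B)\,v^i\chi=v^{-r}\,Q(\underline H_{s_1}\cdots\underline H_{s_r}), \tag{3.1}$$
*and all weights lie in $[-2r,0]$.*

*Proof.* We first compute the eigenvalues for Bott–Samelson bimodules, working with rational coefficients. The tilting sheaf $T_s$ corresponding to $B_s$ has a standard filtration
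$$0\to\Delta_s\to T_s\to\Delta_e\to0 .$$
The multiplication map $B_s\to R$ is equivariant. Our Weil structure therefore induces the untwisted one on $\Delta_e$.

The mixed structure of [BY] can be Tate twisted to have this property too. Its class is then $v^{-1}\underline H_s$, in the conventions of [E2]. The two Weil structures differ by an automorphism of $T_s$. Since $\mathrm{End}(T_s)$ is local, this automorphism acts on $\Delta_s$ and $\Delta_e$ by the same scalar modulo $I$. That scalar is $1$, so the two structures have the same class.

By convolution, the sheaf attached to $B_{s_1}\cdots B_{s_r}$ has class $v^{-r}\underline H_{s_1}\cdots\underline H_{s_r}$. This class involves only integral Tate twists of the constant sheaves on the strata. Hence the eigenvalues of $\theta_B$ on $V_\chi(B)$ are of the form $\zeta_\chi\mathbf q^{i/2}$ with $i\equiv\epsilon_\chi$.

The character formula for mixed tilting representations [E2, Section 4.1] says that the class $\underline H_w$ has graded character $Q_w(v)$. This gives (3.1) for generalized eigenspaces. The coefficient of $\underline H_y$ in $\underline H_{s_1}\cdots\underline H_{s_r}$ has exponents of absolute value at most $r-l(y)$, and those of $Q_y(v)$ have absolute value at most $l(y)$. The bound on weights follows.

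For any homogeneous $B$, Lemma 3.1 and (2.4) show that conjugation by $\theta_B$ is diagonalizable on $\mathrm{End}\,V_\chi(B)$. So $\theta_B$ is semisimple on $V_\chi(B)$. Choose a Bott–Samelson bimodule $B'$ with $V_\chi(B')\ne0$. The same results, applied to $\mathrm{Hom}(V_\chi(B'),V_\chi(B))$, show that eigenvalues on the two spaces have ratios in $\mathbf q^{\mathbb Z}$. This proves the first assertion. ∎

Call an equivariant bimodule *short* if it is a Bott–Samelson bimodule of length at most $N$, or the dual of one. By Proposition 3.2 and Lemma 2.3, the weights of a short bimodule lie in an interval of length $2N$ independent of $\chi$. Every indecomposable object of $\mathcal S$ is a summand of a Bott–Samelson bimodule for a reduced word. Hence every indecomposable projective is a summand of $\Lambda\otimes[B]$ for some short $B$.

From now on, morphisms in $\mathcal T$ have coefficients in $\Lambda$. We say that $x$ has *type* $k\in\mathbb Z/(\ell-1)$ if $u\cdot x=u^kx$ for all $u\in\mu$. Since $\ell-1$ is invertible, every morphism between equivariant objects is a sum of morphisms of the various types.

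**Lemma 3.3.** *Let $B$ and $B'$ be short, and let $x:[B]\to[B']$ have type $k$. Then $x$ raises weights by $2k$ modulo $m$.*

*If $\ell>2N+1$, there is an integer $n$, independent of $\chi$, such that $x$ raises all weights by exactly $2n$. If moreover $B=B'$ and $k=0$, one can take $n=0$.*

*Proof.* By Lemma 3.1, the image of $x$ in (2.2) is a sum $\sum_n x_n$ with $u\cdot x_n=u^nx_n$ for all $u\in\Gamma$. Restricting to $\mu$, we see that $x_n=0$ unless $n\equiv k\pmod{\ell-1}$. By (2.4), $x_n$ raises weights by $2n$.

The integers $n$ with $x_n\neq0$ lie in an interval of length $2N$, which is $[-N,N]$ when $B=B'$. If $\ell-1>2N$, such an interval meets a class modulo $\ell-1$ at most once. ∎

Let $B$ be short, and let $e$ be a $\mu$-invariant idempotent of $\mathrm{End}[B]$. By Lemma 3.3, the space $eV_\chi(B)$ is graded by $\mathbb Z$ if $\ell>2N+1$, and by $\mathbb Z/m$ otherwise. We may therefore define
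$$\mathrm{gch}(B,e)=\sum_{\chi,i}\dim\big(eV_\chi(B)\big)^i\,v^i\chi ,$$
with coefficients in $\mathbb A$.

### 3.3. Indecomposable projectives

We now assume that $\ell$ is good.

**Lemma 3.4.** *Let $B$ and $B'$ be short.*

1. *Every $\mu$-invariant idempotent of $\mathrm{End}[B]$ is a sum of orthogonal $\mu$-invariant idempotents which are primitive in $\mathrm{End}[B]$.*
2. *Let $e\in\mathrm{End}[B]$ and $e'\in\mathrm{End}[B']$ be $\mu$-invariant primitive idempotents with isomorphic images. Then $\mathrm{gch}(B',e')=v^{2k}\,\mathrm{gch}(B,e)$ for some integer $k$.*

*Proof.* (1) Let $e$ be invariant, and put $E=e\,\mathrm{End}[B]\,e$. By Theorem 1.1, each $u\in\mu$ induces an automorphism of every $\mathrm{End}\,V_\chi(B)$. For a primitive idempotent $f\in E$, the images of $f$ and $u\cdot f$ thus have the same unipotent character. They are isomorphic, because $\ell$ is good.

Consequently $\mu$ preserves each simple factor of $E/\mathrm{rad}\,E$. Such a factor is a matrix algebra over $\overline{\mathbb F}_\ell$. A generator of $\mu$ acts on it by conjugation by a matrix whose $(\ell-1)$-st power is scalar, and this matrix is diagonalizable. So the identity of $E/\mathrm{rad}\,E$ is a sum of invariant orthogonal idempotents of rank one.

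The map $E^\mu\to(E/\mathrm{rad}\,E)^\mu$ is surjective, by averaging. Its kernel is topologically nilpotent, so these idempotents lift to $E^\mu$.

(2) Choose an isomorphism $x=e'xe$ between the images, and decompose it by type. The non-isomorphisms between two indecomposable projectives form a subgroup. Hence one component of $x$ is an isomorphism. Apply Lemma 3.3 to that component. ∎

*Proof of Theorem 1.2.* By Lemma 3.4(1), $P$ is the image of an invariant primitive idempotent $e\in\mathrm{End}[B]$, with $B$ short. Set $P(v)=\mathrm{gch}(B,e)$. By Lemma 3.4(2), this is well defined up to a power of $v^2$. Assertion (1) is immediate.

For (2), note that $\theta_B$ belongs to the unit group of a finite $\mathbb Z_\ell$-algebra. Let $\theta'$ be its prime-to-$\ell$ part, which is a limit of powers of $\theta_B$. It acts on $V_\chi^i(B)$ by the root of unity of order prime to $\ell$ that is congruent to $\zeta_\chi\mathbf q^{i/2}$.

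Since $\mathbf q^{\ell-1}\equiv1$, this scalar depends only on $\chi$ and on $i$ modulo $m$. By Lemma 3.3, $\theta'$ commutes with $e$ on each $V_\chi(B)$. For every exponent $i$ of $d_{\chi,P}(v)$, this scalar is therefore an eigenvalue of $e\theta'e\in\mathrm{End}(P)$. The algebra $\mathrm{End}(P)$ is local, so all eigenvalues of this element have the same reduction. We take this reduction to be $c_P$.

For (3), the anti-equivalence of Lemma 2.3 preserves the quotient (2.2). It therefore determines a permutation $\dagger$ of the unipotent characters, with isomorphisms
$$V_{\chi^\dagger}(\mathbb DB)\cong\mathrm{Hom}_K(V_\chi(B),K)$$
that are natural on $\mathcal T$. Under them, $\theta_{\mathbb DB}$ is the inverse transpose of $\theta_B$. By Proposition 3.2, it follows that $\zeta_{\chi^\dagger}=\zeta_\chi^{-1}$, and that weight $i$ is paired with weight $-i$.

Let $P^\dagger$ be the image of $\mathbb De$. This idempotent is invariant and primitive, and $\mathbb DB$ is short. Computing $P^\dagger(v)$ from it gives the formula in (3).

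For a Bott–Samelson bimodule $B$ we have $\mathbb DB\cong B$ in $\mathcal S$. So $\chi$ and $\chi^\dagger$ have the same multiplicity in $[B]$. By (3.1) at $v=1$, the unipotent characters of these representations span the same space as the $R_w$. Hence $\langle\chi^\dagger,R_w\rangle=\langle\chi,R_w\rangle$ for all $w$.

In classical type, these multiplicities determine a unipotent character [DiM, Section 6]. Then $\chi^\dagger=\chi$ for all $\chi$. So $P^\dagger$ and $P$ have the same unipotent character, and are isomorphic. ∎

## 4. Applications

### 4.1. The graded Dudas–Malle theorem

*Proof of Theorem 1.3.* For each $y\in\mathbf W$, choose a reduced word, and let $B_{\underline y}$ be its Bott–Samelson bimodule. Let $B_y$ be the indecomposable summand of $B_{\underline y}$ that occurs for no shorter word. It has multiplicity one, and its characterization shows that $B_y^u\cong B_y$.

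The corresponding factor $\mathbb F_\ell$ of $\mathrm{End}_{\mathcal S}(B_{\underline y})/\mathrm{rad}$ is therefore $\mu$-stable. Lift its identity to a $\mu$-invariant idempotent $e_y$. This makes $B_y$ equivariant for $\mu$. Put
$$g_y=\mathrm{gch}(B_{\underline y},[e_y]).$$
We show that $g_y=v^{-l(y)}Q_y(v)$.

Write $\langle k\rangle$ for multiplication of an equivariant structure by $u^k$. For $w\in\mathbf W$, the multiplicity spaces $\mathrm{Hom}_{\mathcal S}(B_y,B_{\underline w})/\mathrm{rad}$ are representations of $\mu$ over $\mathbb F_\ell$. They have bases of eigenvectors, which lift to eigenvectors. We get a $\mu$-equivariant decomposition of $B_{\underline w}$ into bimodules $B_y\langle k\rangle$.

To find the multiplicities, extend scalars to the $I$-adic completion of $R[1/\ell]$. The logarithm identifies this ring with a completed polynomial ring, on which $u$ acts by $u^k$ in degree $k$. Then $B_{\underline w}$ becomes the completion of the usual graded Bott–Samelson bimodule.

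By (KL), each $B_y$ stays indecomposable. By Soergel's theorem for Weyl groups [So], the graded multiplicities $n_{y,k}$ in characteristic zero are given by
$$v^{-l(w)}\,\underline H_{s_1}\cdots\underline H_{s_{l(w)}}=\sum_{y,k}n_{y,k}\,v^{-2k-l(y)}\,\underline H_y , \tag{4.1}$$
where $(s_1,\dots,s_{l(w)})$ is the word chosen for $w$. The Krull–Schmidt theorem for $\mu$-equivariant bimodules shows that our integral decomposition has the same multiplicities, with $k$ read modulo $\ell-1$.

An equivariant map $B_y\langle k\rangle\to B_{\underline w}$ has type $-k$, by (2.3). Lemma 3.3 and (3.1) now give
$$v^{-l(w)}\,Q(\underline H_{s_1}\cdots\underline H_{s_{l(w)}})\equiv\sum_{y,k}n_{y,k}\,v^{-2k}g_y\pmod{v^m-1}.$$
Compare this with the image of (4.1) under $Q$. Induction on length yields $g_w\equiv v^{-l(w)}Q_w(v)$ modulo $v^m-1$. If $\ell>2N+1$, both sides have exponents in $[-2N,0]$, so they are equal. In either case we have equality over $\mathbb A$.

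Finally, decompose $[e_w]$ as in Lemma 3.4(1). Each primitive summand contributes some $v^{2k}P(v)$ to $g_w$. ∎

### 4.2. Parity

*Proof of Theorem 1.4.* By Theorem 1.2(3), there is an integer $k$ such that $d_{\chi,P}(v)$ and $d_{\psi,P}(v)$ are both invariant under the involution $i\mapsto2k-i$ of the exponents. Their values at $1$ are odd, so each has an exponent fixed by this involution. Call these exponents $i$ and $j$.

If $\ell>2N+1$, then $i=j=k$. Otherwise $i-j$ is $0$ or $\ell-1$ modulo $m$. In that case $\ell-1$ is even and, by hypothesis, $\mathbf q^{(\ell-1)/2}\equiv1$.

In both cases $i\equiv j\pmod2$ and $\mathbf q^{i/2}\equiv\mathbf q^{j/2}$. Theorem 1.2(2) gives $\epsilon_\chi=\epsilon_\psi$ and $\zeta_\chi\equiv\zeta_\psi$. Since $\chi$ and $\psi$ are fixed by $\dagger$, both roots of unity lie in $\{\pm1\}$. As $\ell$ is odd, they are equal. ∎

### 4.3. A bound on the weights

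Let $a(w)$ be Lusztig's $a$-function on $\mathbf W$, and let $Q_{w,\chi}(v)$ be the coefficient of $\chi$ in $Q_w(v)$. By the hard Lefschetz theorem, $Q_{w,\chi}(v)=Q_{w,\chi}(v^{-1})$. We also use the following facts about leading coefficients.

**Theorem 4.1** ([L2, Chapters 5 and 6])**.**

1. *If $Q_{w,\chi}\ne0$, then $a_\chi\ge a(w)$.*
2. *The degree of $Q_{w,\chi}$ is at most $a_\chi$, and it is less than $a_\chi$ when $a(w)\ne a_\chi$.*
3. *For every $\chi$, there is $w$ with $a(w)=a_\chi$ such that $Q_{w,\chi}$ has degree $a_\chi$.*

*Proof of Theorem 1.5.* The two congruences follow from Theorem 1.2(2), since $\psi$ occurs in $P_\psi(v)$ with exponent $0$.

For the inequality, choose $w$ for $\psi$ as in Theorem 4.1(3). Suppose $P_{\psi'}$ occurs in the expansion of $Q_w(v)$ given by Theorem 1.3. Then $a_{\psi'}\ge a_\psi$, by Theorem 4.1(1). By (U), such a projective contains $\psi$ only if $\psi'=\psi$.

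Hence $m_{w,P_\psi}(v)=Q_{w,\psi}(v)$, and this polynomial contains both $v^{a_\psi}$ and $v^{-a_\psi}$. By nonnegativity we have, coefficient by coefficient,
$$v^{a_\psi}d_{\chi\psi}(v)\le Q_{w,\chi}(v),\qquad v^{-a_\psi}d_{\chi\psi}(v)\le Q_{w,\chi}(v).$$

Now let $\chi\ne\psi$, and let $v^i$ occur in $d_{\chi\psi}(v)$. Then $a_\chi>a_\psi=a(w)$, by (U). Theorem 4.1(2) and the symmetry of $Q_{w,\chi}$ give $|i|+a_\psi<a_\chi$. ∎

*Proof of Corollary 1.6.* Evenness follows from Theorem 1.4, because $\langle\psi,P_\psi\rangle=1$. In these types every $\epsilon_\chi$ is zero and every $\zeta_\chi$ is $\pm1$. By Theorem 1.5, an exponent $i$ of $d_{\chi\psi}(v)$ is therefore even and satisfies $q^{i/2}\equiv-1$. So $i$ is a nonzero multiple of $d$, and $d\le|i|<a_\chi-a_\psi$. ∎

**Example 4.2.** Take $\mathbf G^{\mathrm F}=\mathrm{SO}_5(q)$ and $\ell\mid q+1$, under the hypotheses of Theorem 1.5. The cuspidal unipotent character $\theta_{10}$ has $a=1$ and $\zeta=-1$. The Steinberg character has $a=4$ and $\zeta=1$. Theorems 1.2 and 1.5 force
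$$d_{\mathrm{St},\theta_{10}}(v)=c\,(v^2+v^{-2})$$
for an integer $c\ge0$.

For a Coxeter element $w$, the coefficients of $\theta_{10}$ and $\mathrm{St}$ in $Q_w(v)$ are $1$ and $(v+v^{-1})^2$. So Theorem 1.3 gives $c\le1$. Okuyama and Waki [OW] show that the decomposition number is $2$. Thus $c=1$, and the bound in Theorem 1.5 is attained.

They also show that this decomposition number is $1$ when $\ell=3$ divides $q+1$ exactly once. In that case $q$ is not a square modulo $\ell$. So the condition on $\ell$ and $\mathbf q$ in Theorem 1.4 cannot be omitted.
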